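\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ $\square$\medskip}
\newcommand{\be}{\beta_1^{(2)}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\begin{document}

\title{Cost and the first $L^2$-Betti number of groups satisfying a law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the first $L^2$-Betti number vanishes for every countable group satisfying a law, and for every finitely generated group with an asymptotic cone without cut points. A finitely generated group of infinite exponent which satisfies a law has fixed price 1. So does every infinite boundedly generated group.
\end{abstract}

MSC classification numbers: 20F69 (primary); 37A20, 20F50, 60B15 (secondary)

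\section{Introduction}

Let $G$ be a finitely generated infinite group. We say that $G$ \emph{satisfies a law} if there is a nontrivial element $w$ of a free group $F_r$ such that $w(g_1,\ldots,g_r)=1$ for all $g_1,\ldots,g_r\in G$. It is \emph{boundedly generated} if $G=C_1C_2\cdots C_k$ for some cyclic subgroups $C_i$. It has \emph{fixed price 1} if all its essentially free probability measure preserving actions have cost 1; see \cite{Ga,KM} for the theory of cost. Gaboriau \cite{Ga2} showed that the cost $c$ of any such action bounds the first $L^2$-Betti number:
\begin{equation}\label{ineq} \be(G)\leq c-1. \end{equation}

Does a law force $\be(G)=0$? For Burnside groups this question goes back to Gaboriau (see \cite{FK}). The answer is positive for amenable groups \cite{CG}, but a law does not imply amenability. The absence of free subgroups is not enough either, since Osin \cite{Os} constructed finitely generated torsion groups with $\be>0$. Feldkamp and Kionke \cite{FK} proved vanishing for Burnside groups of large prime exponent. We also understand that Donoso-Echenique and Silva \cite{DES} have shown that the free Burnside groups of large odd exponent admit actions of cost 1. These results concern particular laws, and we know of no earlier result for an arbitrary one. For boundedly generated groups the vanishing of $\be$ is known \cite{PT}, and Shusterman \cite{Sh} proved a conjecture of Ab\'ert, Jaikin-Zapirain and Nikolov \cite{AJN} that the rank gradient vanishes in the residually finite case. Neither statement gives fixed price.

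In this note we answer the question on laws and prove fixed price 1 for boundedly generated groups. We start from the method of Kar and Nikolov \cite{KN}, who treat Artin groups, mapping class groups and $\mathrm{Aut}(F_n)$ by assembling them from subgroups of fixed price 1 with infinite intersections. Their gluing step comes from \cite{Ga,AJN}, and it has been developed further in \cite{AGN,ABFG}. The step works because an infinite intersection gives infinitely many disjoint contacts between two cosets, so that a very sparse sample of the group still contains one of them. We observe that the contacts may be replaced by paths making a bounded number of arbitrarily long jumps. Laws and bounded generation both produce such paths.

\begin{theorem}\label{main}
Let $G$ be a finitely generated infinite group.
\begin{itemize}
\item If $G$ satisfies a law then $\be(G)=0$.
\item If $G$ satisfies a law, and either has infinite exponent or contains an infinite amenable subgroup, then $G$ has fixed price 1.
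\item If $G$ is boundedly generated then $G$ has fixed price 1.
\end{itemize}
\end{theorem}

The three parts are contained in Theorems \ref{betti}, \ref{law} and \ref{bounded} respectively. By \cite{AN}, the groups in the last two parts have rank gradient zero along every normal chain with trivial intersection.

A group of finite exponent may have no infinite amenable subgroup with which to begin the gluing. In section \ref{cones} a long stretch of a random walk takes the place of that subgroup, and we average along the stretch instead of sampling it. This gives a purely geometric result, Theorem \ref{cut}: if $\be(G)>0$ then every asymptotic cone of $G$ has a cut point. The same holds for non-amenable groups with nonzero first $\ell^p$-cohomology.

For $\be$ the question on laws is thus settled completely. For cost one case remains, that of groups of finite exponent all of whose amenable subgroups are finite. Tarski monsters of prime exponent are examples. We do not know whether these groups have fixed price 1.

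\section{Basic results on cost}\label{basic}

Throughout, $G$ is an infinite group with a finite symmetric generating set $S$. We first list the facts about cost that we quote. Parts (i) and (ii) are in \cite{Ga,KM}, and part (iii) is due to Ab\'ert and Weiss \cite{AW}.

\begin{proposition}\label{cost} The following hold.\medskip

(i) Every essentially free action of an infinite group has cost at least 1, and infinite amenable groups have fixed price 1.\medskip

(ii) If $E$ is a measure preserving equivalence relation on a probability space $(\Omega,\mu)$ and $A\subset\Omega$ meets almost every class, then $E|_A$ has cost $\mathrm{cost}(E)-1+\mu(A)$, computed with the measure $\mu$.\medskip

(iii) Among the essentially free actions of a finitely generated group $G$, the Bernoulli action on $[0,1]^G$ has the largest cost.
\end{proposition}

We therefore work only with the Bernoulli action on $\Omega=[0,1]^G$, given by $(g\omega)(u)=\omega(g^{-1}u)$. A \emph{graphing} is a countable family of restrictions of elements of $G$ to Borel subsets of $\Omega$, and its cost is the sum of the measures of these subsets. For almost every $\omega$ the map $u\mapsto u^{-1}\omega$ identifies $G$ with the orbit of $\omega$. The orbits of a subgroup $K$ become the left cosets $uK$, and a graphing generates a random equivalence relation on $G$.

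Given $0<\delta<1$, call $u\in G$ \emph{marked} (at level $\delta$) if $\omega(u)<\delta$. Elements are marked independently with probability $\delta$, so almost surely every coset of a given infinite subgroup contains marked elements. A graphing \emph{connects $K$ at level $\delta$} if almost surely any two marked elements in the same left coset of $K$ are equivalent. It then connects $K$ at every lower level as well. An infinite subgroup $K$ is \emph{cheap} if for every $\epsilon>0$ some graphing of cost less than $\epsilon$ connects $K$ at some positive level. Note that finitely many cheap subgroups can be connected at a common, arbitrarily low level with arbitrarily small total cost.

\begin{proposition}\label{cheap} Let $K$ be an infinite subgroup of $G$.\medskip

(i) If $K$ has fixed price 1 then $K$ is cheap.\medskip

(ii) If $K$ is cheap then so is every conjugate of $K$.\medskip

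(iii) If $K$ is cheap and normal then $G$ has fixed price 1.
\end{proposition}

\begin{proof}
For (i), Proposition \ref{cost} (ii) shows that the restriction of the orbit relation of $K$ to $\{\omega:\omega(1)<\delta\}$ has cost $\delta$.

Now let $K$ be cheap, and let $\Phi$ have cost less than $\epsilon$ and connect $K$ at a level $\delta<\epsilon$. For $g\in G$ fix an enumeration of $gK$. Let $\Psi_g$ be the graphing that joins each marked $u$ to the first marked element of $ugK$. It has cost $\delta$. If $v\in ugKg^{-1}$ then $vgK=ugK$, so $\Phi\cup\Psi_g$ connects $gKg^{-1}$ at level $\delta$. This proves (ii).

Suppose that $K$ is also normal, and add $\Psi_s$ to $\Phi$ for every $s\in S$. If $u\in zK$ is marked then $usK=zsK$, so the marked elements of $zK$ are equivalent to those of $zsK$. Hence all marked elements are equivalent. We can join each unmarked element to a marked one at cost $1-\delta$. The Bernoulli action therefore has cost at most $1+(|S|+1)\epsilon$, and (iii) follows from Proposition \ref{cost}.
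\end{proof}

The next result is our form of the gluing step. The case $m=0$, $g=1$ is that of two subgroups with infinite intersection, which is the case used in \cite{KN}. Connecting large clusters by a sparse independent sample is a familiar device in the theory of cost; see for instance \cite{HP,FMW}.

\begin{proposition}\label{glue}
Let $H,H',K_1,\ldots,K_m$ be cheap subgroups, where $m\geq0$, and let $g\in G$. Suppose that there are infinitely many sequences $(u_0,\ldots,u_m)$ in $G$, pairwise disjoint as sets, such that
\[ u_0\in H,\qquad u_{i-1}^{-1}u_i\in K_i\quad(1\leq i\leq m),\qquad u_m\in gH'. \]
Then $\langle H,gH'g^{-1}\rangle$ is cheap.
\end{proposition}

\begin{proof}
Take a graphing of cost less than $\epsilon$ that connects $H$, $H'$ and all the $K_i$ at a level $\delta$. For $z\in G$ let $\kappa(z)$ be the equivalence class containing the marked elements of $zH$.

The translates by $z$ of the given sequences are disjoint, and each consists entirely of marked elements with probability at least $\delta^{m+1}$. These events are independent, so almost surely one of them occurs. Consecutive terms of a marked sequence lie in one coset of some $K_i$ and so are equivalent. Thus almost surely, for every $z$, the class $\kappa(z)$ also contains the marked elements of $zgH'$.

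It follows that $\kappa(z)$ depends only on $zH$, and also only on $zgH'$. So $\kappa$ is constant on the left cosets of $\langle H,gH'g^{-1}\rangle$. Each marked element $u$ belongs to $\kappa(u)$, and hence the same graphing connects $\langle H,gH'g^{-1}\rangle$ at level $\delta$.
\end{proof}

\begin{proposition}\label{maximal}
Every cheap subgroup lies in a maximal cheap subgroup. If $G$ has a cheap subgroup but does not have fixed price 1, then it has at least two maximal cheap subgroups.
\end{proposition}

\begin{proof}
Let $K$ be cheap. By Proposition \ref{glue} with $m=0$, two cheap subgroups containing $K$ generate a cheap subgroup. As $G$ is countable, the union $\bar K$ of all cheap subgroups containing $K$ is the union of a chain $K=K_1\leq K_2\leq\cdots$ of cheap subgroups.

Choose graphings $\Phi_j$ of cost less than $2^{-j}\epsilon$ connecting $K_j$ at levels $\delta_j\leq\delta_1$. Let $u,v$ be marked at level $\delta_1$ with $v\in uK_j$. Then $\Phi_1$ makes them equivalent to elements $u'\in uK$ and $v'\in vK$ that are marked at level $\delta_j$, and $\Phi_j$ makes $u'$ equivalent to $v'$. So $\bigcup_j\Phi_j$ connects $\bar K$ at level $\delta_1$. Hence $\bar K$ is cheap, and it is maximal by construction.

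Conjugation permutes the maximal cheap subgroups by Proposition \ref{cheap} (ii). If there is only one, it is normal and Proposition \ref{cheap} (iii) applies.
\end{proof}

Finally we need the upper semicontinuity of the Bernoulli cost on the space of marked groups (compare \cite{CGS}). Recall that groups $G_n$ with generating $k$-tuples converge to a group $G'$ with a generating $k$-tuple if, for each radius, the labelled balls in the Cayley graphs of $G_n$ and $G'$ agree for all large $n$.

\begin{proposition}\label{limit}
If $G_n\to G'$ and $G'$ has fixed price 1, then the costs $c_n$ of the Bernoulli actions of $G_n$ satisfy $\limsup c_n\leq1$.
\end{proposition}

\begin{proof}
Let $(g_j|_{D_j})_{j\geq1}$ be a graphing of cost less than $1+\epsilon$ generating the Bernoulli orbit relation of $G'$. There is an $\ell$ with the following property: outside an exceptional set of measure less than $\epsilon$, each $\omega$ is joined to its images under the $k$ generators by paths of length at most $\ell$ that use only the first $\ell$ maps. Discard the other maps. Replace $D_1,\ldots,D_\ell$ by sets depending on finitely many coordinates, so close to the original ones that the cost stays below $1+2\epsilon$ and the new exceptional set has measure less than $2\epsilon$. Now add the restrictions of the $k$ generators to the new exceptional set.

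We obtain a generating graphing of cost less than $1+(2k+2)\epsilon$. Its definition, its cost and the paths showing that it generates involve only a finite ball in $G'$. So for large $n$ the same rule gives a generating graphing of the same cost for $G_n$.
\end{proof}

\section{Groups satisfying a law}\label{laws}

A sequence in $G$ \emph{tends to infinity} if it eventually leaves every finite set. Any sequence has a subsequence that is constant or tends to infinity. By a \emph{reduced product of length $m\geq1$} we mean a sequence
\[ g_n=h_{1,n}h_{2,n}\cdots h_{m,n},\qquad h_{i,n}\in H_i, \]
where $H_1,\ldots,H_m$ are maximal cheap subgroups with $H_i\neq H_{i+1}$, and each of the $m$ sequences $(h_{i,n})_n$ tends to infinity. A subsequence of a reduced product is again one.

\begin{theorem}\label{law}
Let $G$ be a finitely generated infinite group satisfying a law. If $G$ contains an infinite amenable subgroup, or if the orders of its elements are unbounded, then $G$ has fixed price 1.
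\end{theorem}

The proof rests on the following Lemma, which holds in any finitely generated group. It says that maximal cheap subgroups behave, for products of bounded length, like the peripheral subgroups of a relatively hyperbolic group.

\begin{lemma}\label{reduced}
Every reduced product tends to infinity.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{reduced}]
Take a counterexample of least length $m$, so that $m\geq2$. After passing to a subsequence we have $h_{1,n}\cdots h_{m,n}=g$ for all $n$. By minimality the products $p_{i,n}=h_{1,n}\cdots h_{i,n}$ with $1\leq i<m$ tend to infinity. Passing to a further subsequence, we may assume that the sets $\{p_{1,n},\ldots,p_{m-1,n}\}$ are pairwise disjoint. Now
\[ p_{1,n}\in H_1,\qquad p_{i-1,n}^{-1}p_{i,n}\in H_i\quad(1<i<m),\qquad p_{m-1,n}\in gH_m. \]
Proposition \ref{glue} shows that $\langle H_1,gH_mg^{-1}\rangle$ is cheap. Both subgroups are maximal, so $H_1=gH_mg^{-1}$.

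If $m=2$ then $g\in H_1H_2$, and this gives $H_1=H_2$, a contradiction. If $m\geq3$, put $h'_n=h_{m,n}\,g^{-1}h_{1,n}\,g\in H_m$. Then
\[ h_{2,n}\cdots h_{m-1,n}\,h'_n=g. \]
Along a subsequence $h_n'$ either tends to infinity or is constant. We get a constant reduced product of length $m-1$ in the first case and of length $m-2$ in the second. Both contradict the choice of $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{law}]
Let the law be given by a nonempty freely reduced word $w(x_1,\ldots,x_r)$. Assume first that $G$ has an infinite amenable subgroup, and suppose that $G$ does not have fixed price 1. By Propositions \ref{cheap} (i) and \ref{maximal} there are two distinct maximal cheap subgroups $H$ and $H'$. They are infinite, so we can choose $a_{j,n}\in H$ and $b_{j,n}\in H'$ for $1\leq j\leq r$ such that all the sequences
\begin{equation}\label{syll} a_{j,n}^{\pm1},\qquad b_{j,n}^{\pm1},\qquad a_{i,n}^{-1}a_{j,n},\qquad b_{i,n}b_{j,n}^{-1}\qquad(i\neq j) \end{equation}
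tend to infinity. Substitute $x_j=a_{j,n}b_{j,n}$ in $w$. Two adjacent factors come from the same subgroup only in the middle of a subword $x_i^{-1}x_j$ or $x_ix_j^{-1}$, and there $i\neq j$. After multiplying such pairs together we have a product of terms from (\ref{syll}), taken alternately from $H$ and $H'$. This is a reduced product which equals 1 for every $n$, contradicting Lemma \ref{reduced}.

Next assume that $G$ has elements $t_n$ whose orders tend to infinity. Let $G_n$ be the group $G$ marked with the generators $(S,t_n)$. The space of marked groups is compact, so a subsequence converges to a group $G'$. The law $w$ holds in $G'$, and the last generator of $G'$ has infinite order. By the first part $G'$ has fixed price 1. Every $G_n$ is isomorphic to $G$, so Proposition \ref{limit} shows that the Bernoulli action of $G$ has cost 1. Proposition \ref{cost} completes the proof.
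\end{proof}

Every infinite 2-group has an infinite abelian subgroup \cite{He}, so we obtain the following.

\begin{corollary}
A finitely generated infinite group whose exponent is a power of 2 has fixed price 1.
\end{corollary}

\section{Boundedly generated groups}\label{bg}

The argument here does not need the factors to be cyclic.

\begin{theorem}\label{bounded}
Let $G$ be a finitely generated infinite group. Suppose that $G=C_1C_2\cdots C_k$, where each subgroup $C_i$ is finite or has fixed price 1. Then $G$ has fixed price 1.
\end{theorem}

\begin{proof}
Some $C_i$ is infinite, and every infinite $C_i$ lies in a maximal cheap subgroup. Suppose that $G$ does not have fixed price 1. By Proposition \ref{maximal} there are two maximal cheap subgroups, and by alternating between them we get a reduced product $(g_n)$ of length $k+1$.

Say that a sequence has \emph{type $m$} if it has the form $h_{1,n}\cdots h_{m,n}\,g$, a reduced product of length $m$ followed by a constant $g$. We claim that if $(y_n)$ has type $m\geq2$ and $c_n\in C_i$, then a subsequence of $(y_nc_n)$ has type at least $m-1$. This is clear if $(c_n)$ has a constant subsequence. Otherwise $c_n$ tends to infinity, and the elements $c'_n=gc_ng^{-1}$ lie in a single maximal cheap subgroup $H$. We have
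\[ y_nc_n=h_{1,n}\cdots h_{m,n}\,c'_n\,g. \]
If $H\neq H_m$, this has type $m+1$. If $H=H_m$, pass to a subsequence along which $h_{m,n}c'_n$ tends to infinity or is constant. The type is then $m$ or $m-1$ respectively, which proves the claim.

Write $g_n=c_{1,n}\cdots c_{k,n}$ with $c_{i,n}\in C_i$, and apply the claim $k$ times. A subsequence of $g_nc_{k,n}^{-1}\cdots c_{1,n}^{-1}$ then has type at least 1, so it tends to infinity by Lemma \ref{reduced}. But this sequence is identically 1.
\end{proof}

\section{Asymptotic cones}\label{cones}

We write $|u|$ for the word length with respect to $S$, and we give the Cayley graph the edges $(u,us)$. Let $\mathfrak u$ be a nonprincipal ultrafilter on $\mathbb N$ and let $L_n$ be positive integers with $\lim_{\mathfrak u}L_n=\infty$. The corresponding \emph{asymptotic cone} is the ultralimit of the Cayley graph, based at 1, with its metric divided by $L_n$. It is a geodesic metric space, and every asymptotic cone of $G$ is isometric to one of this form. A \emph{cut point} is a point whose complement is disconnected.

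For $f:G\to\mathbb R$ put $|\nabla f|(u)=\max_{s\in S}|f(us)-f(u)|$. For $1<p<\infty$ we have the standard identification
\[ H^1(G,\ell^p(G))=\{f:\ |\nabla f|\in\ell^p(G)\}\,/\,(\ell^p(G)+\mathbb R). \]
Amenable groups have $\be=0$ \cite{CG}. For non-amenable $G$ we have $\be(G)>0$ if and only if $H^1(G,\ell^2(G))\neq0$ \cite{BV}.

\begin{theorem}\label{cut}
Let $G$ be a finitely generated non-amenable group such that $H^1(G,\ell^p(G))\neq0$ for some $1<p<\infty$. Then every asymptotic cone of $G$ has a cut point. In particular this is true of every finitely generated group with $\be(G)>0$.
\end{theorem}

Fix $f\notin\ell^p(G)+\mathbb R$ with $|\nabla f|\in\ell^p(G)$. Let $(s_t)_{t\in\mathbb Z}$ be independent and uniformly distributed in $S$. Define $X_0=1$ and $X_t=X_{t-1}s_t$ for all $t\in\mathbb Z$, so that $(X_t)_{t\geq0}$ and $(X_{-t})_{t\geq0}$ are independent simple random walks. Let $P$ be their Markov operator. By Kesten's theorem its norm $\rho$ on $\ell^2(G)$ is less than 1. Since $P$ is a contraction of $\ell^1$ and of $\ell^\infty$, interpolation shows that the Green operator $\mathcal G=\sum_{t\geq0}P^t$ is bounded on $\ell^a(G)$ for every $1<a<\infty$.

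We need two facts about the walk. The first is known \cite{ALP,Go}, and the second is an application of Kac's moment formula. We include the short proofs.

\begin{lemma}\label{jump}
There are $\eta>0$ and $r\in\mathbb N$ such that the event
\[ E=\{\,|f(X_a)-f(X_{-b})|\geq\eta\ \text{ for all }a,b\geq r\,\} \]
has positive probability.
\end{lemma}

\begin{proof}
For every $u\in G$ we have
\[ \EE\sum_{t\geq0}|f(uX_{t+1})-f(uX_t)|\leq(\mathcal G|\nabla f|)(u)<\infty, \]
so $f(uX_t)$ converges almost surely as $t\to\infty$. Suppose that $\lim f(X_t)$ is almost surely equal to a constant $\alpha$. The walk visits $u$ with positive probability, so the Markov property gives $f(uX_t)\to\alpha$ almost surely for every $u$. Then $|f-\alpha|\leq\mathcal G|\nabla f|\in\ell^p(G)$, contrary to the choice of $f$.

Hence $\lim f(X_t)$ and $\lim f(X_{-t})$ are independent copies of a nonconstant random variable. They differ with positive probability, and the Lemma follows.
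\end{proof}

\begin{lemma}\label{moment}
For each integer $q\geq2$ there is a constant $C$ such that, for all $N\geq1$ and all nonnegative $\varphi\in\ell^q(G)$,
\[ \EE\sum_{u\in G}\Big(\sum_{0\leq t<N}\varphi(X_t^{-1}u)\Big)^q\leq CN\|\varphi\|_q^q. \]
\end{lemma}

\begin{proof}
Put $\psi(v)=\varphi(v^{-1})$, so that $\varphi(X_t^{-1}u)=\psi(u^{-1}X_t)$. The left hand side is at most
\[ q!\sum_{0\leq t_1\leq\cdots\leq t_q<N}\EE\sum_{u\in G}\prod_{i=1}^q\psi(u^{-1}X_{t_i}). \]
Substituting $v=u^{-1}X_{t_1}$ and using the independence of the increments, we see that the term indexed by $t_1,\ldots,t_q$ equals
\[ \sum_{v\in G}\psi(v)\,P^{t_2-t_1}\big(\psi\,P^{t_3-t_2}(\cdots P^{t_q-t_{q-1}}\psi)\big)(v). \]
Now sum over $t_1<N$ and over all values of the gaps $t_{i+1}-t_i$. This gives the bound $q!\,N\|w_q\|_1$, where $w_1=\psi$ and $w_{j+1}=\psi\cdot\mathcal Gw_j$. For $1\leq j<q$ the operator $\mathcal G$ is bounded on $\ell^{q/j}$, with norm $C_j$ say, and H\"older's inequality gives
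\[ \|w_{j+1}\|_{q/(j+1)}\leq C_j\|\psi\|_q\|w_j\|_{q/j}. \]
Hence $\|w_q\|_1\leq C_1\cdots C_{q-1}\|\varphi\|_q^q$.
\end{proof}

We can now bound the length of a detour around a stretch of the walk. A positive proportion of the translates of $f$ centred on the stretch must change by $\eta$ along the detour, while their gradients are small there on average.

\begin{lemma}\label{detour}
There are numbers $\Lambda(N)\to\infty$ and events $\mathcal E_N$ with $\PP(\mathcal E_N)\to1$ as $N\to\infty$ such that the following holds on $\mathcal E_N$. For every $L\geq N+r$, every path from $X_{-L}$ to $X_L$ that avoids the ball $\{|u|\leq2N\}$ has length at least $N\Lambda(N)$.
\end{lemma}

\begin{proof}
Let $c=\PP(E)/2$. Call a time $t$ \emph{good} if $E$ holds for the shifted walk $(X_t^{-1}X_{t+a})_{a\in\mathbb Z}$. By the ergodic theorem, with probability tending to 1 there are at least $cN$ good times in $[0,N)$.

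Fix an integer $q\geq\max(p,2)$. Let $\varphi_N$ be equal to $|\nabla f|$ on $\{|u|>N\}$ and to zero elsewhere, and put
\[ \epsilon_N=\|\varphi_N\|_q+\frac1N,\qquad h_N(u)=\sum_{0\leq t<N}\varphi_N(X_t^{-1}u). \]
Then $\epsilon_N\to0$. By Lemma \ref{moment} and Markov's inequality,
\begin{equation}\label{small} \|h_N\|_q\leq N^{1/q}\epsilon_N^{1/2} \end{equation}
with probability at least $1-C\epsilon_N^{q/2}$. Let $\mathcal E_N$ be the event that (\ref{small}) holds and that there are at least $cN$ good times in $[0,N)$.

Assume $\mathcal E_N$, and let $u_0,\ldots,u_\ell$ be a path as in the statement. By erasing loops we may suppose that the $u_i$ are distinct. If $t\in[0,N)$ is good then $|f(X_t^{-1}X_L)-f(X_t^{-1}X_{-L})|\geq\eta$, because $L-t\geq r$ and $L+t\geq r$. Moreover $|X_t^{-1}u_i|>N$ for every $i$. Therefore $\sum_{i<\ell}\varphi_N(X_t^{-1}u_i)\geq\eta$. Summing over the good times and applying H\"older's inequality, we get
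\[ c\eta N\leq\sum_{i<\ell}h_N(u_i)\leq\ell^{\,1-1/q}N^{1/q}\epsilon_N^{1/2}. \]
So we may take $\Lambda(N)=\big(c\eta\,\epsilon_N^{-1/2}\big)^{q/(q-1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cut}]
Since $\PP(X_L=u)\leq\rho^L$ for every $u$, there is a $\lambda>0$ such that $\PP(|X_L|\leq\lambda L)\to0$. Consider the cone defined by $\mathfrak u$ and $(L_n)$, with base point $o$. For $k\geq2$ put $N_{n,k}=\lfloor L_n/k\rfloor$. Let $\mathcal F_{n,k}$ be the event that both $|X_{-L_n}|$ and $|X_{L_n}|$ exceed $\lambda L_n$ and that $\mathcal E_{N_{n,j}}$ holds for $2\leq j\leq k$. For fixed $k$ its probability tends to 1 along $\mathfrak u$.

For $\mathfrak u$-almost every $n$ we can therefore take the largest $k\leq n$ with $\PP(\mathcal F_{n,k})>0$, and these values of $k$ tend to infinity along $\mathfrak u$. Choose an outcome in that event, and set $a_n=X_{-L_n}$ and $b_n=X_{L_n}$. The sequences $(a_n)$ and $(b_n)$ define points $a,b$ of the cone, both different from $o$. We show that $o$ separates them.

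Suppose not. The complement of $o$ is locally path connected, so it contains a path from $a$ to $b$. For some $k\geq2$ this path stays at distance greater than $4/k$ from $o$. Choose points $a=y_0,y_1,\ldots,y_m=b$ on it with consecutive distances less than $1/k$. Represent them by sequences in $G$, using $(a_n)$ and $(b_n)$ for the endpoints, and join consecutive representatives by geodesics. For $\mathfrak u$-almost every $n$ we obtain a path from $a_n$ to $b_n$ that avoids the ball of radius $2N_{n,k}$ and has length at most $m(N_{n,k}+1)$. By Lemma \ref{detour} its length is at least $N_{n,k}\Lambda(N_{n,k})$. This is impossible, since $\Lambda(N_{n,k})\to\infty$ along $\mathfrak u$.
\end{proof}

We now return to laws. Dru\c tu and Sapir \cite[Section 6]{DS} proved that if a finitely generated group satisfies a law and is not virtually cyclic, then none of its asymptotic cones has a cut point.

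\begin{theorem}\label{betti}
Let $G$ be a countable group satisfying a law. Then $\be(G)=0$. If $G$ is finitely generated and non-amenable, then $H^1(G,\ell^p(G))=0$ for all $1<p<\infty$.
\end{theorem}

\begin{proof}
The second statement follows from Theorem \ref{cut} and the theorem of Dru\c tu and Sapir. Together with the vanishing of $\be$ for amenable groups, it gives the first statement for finitely generated $G$. In general $G$ is either locally finite, and hence amenable, or an increasing union of infinite finitely generated subgroups. In the latter case these subgroups have $\beta_0^{(2)}=\be=0$, and this property passes to increasing unions \cite[Theorem 7.2]{Lu}.
\end{proof}

\begin{corollary}
Every countable group of finite exponent has vanishing first $L^2$-Betti number. In particular this holds for the free Burnside groups $B(m,n)$, for all $m$ and $n$, and for all their subgroups and quotients.
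\end{corollary}

\end{document}
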